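\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Solve}{\mathsf{Solve}}
\newcommand{\cmso}{\mathsf{CMSO}_2}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Quasipolynomial-time Approximation Schemes for\\ Maximum Independent Set in Induced-minor-free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How well can \textsc{Maximum Weight Independent Set} be approximated on graphs that exclude a fixed graph $H$ as an induced minor? Such classes include the minor-free graphs, the $P_t$-free graphs, and the string graphs. Quasipolynomial-time approximation schemes are known for special choices of $H$, such as disjoint unions of cycles [Bonnet et al., arXiv 2602.18317, 2026], and for intersection graphs given with a planar representation [Adamaszek et al., J.~ACM, 2019]. We give such a scheme for every $H$: a $(1-\eps)$-approximation can be found in expected time $2^{\Oh(\eps^{-2}\log^4 n)}$, or deterministically in time $2^{\Oh(\eps^{-2}\log^6 n)}$. In particular, the scheme applies to string graphs given without a representation.

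On the same classes we obtain quasipolynomial-time approximation schemes for two more general problems:
\begin{itemize}
\item finding a maximum-weight induced subgraph that belongs to a fixed hereditary $\cmso$-definable class of bounded treewidth, for example a maximum-weight induced forest;
\item finding a maximum-weight induced packing of given connected sets, which includes \textsc{$d$-Scattered Set} for even $d$.
\end{itemize}
\end{abstract}

\section{Introduction}

In the \textsc{Maximum Weight Independent Set} problem (MWIS) we are given a graph with nonnegative vertex weights, and we look for a heaviest set of pairwise nonadjacent vertices. On general graphs it is NP-hard to approximate within $n^{1-\eps}$, even with unit weights~\cite{Zuckerman}. It is therefore natural to ask which restrictions on the graph make near-optimal solutions computable. Excluding a fixed minor is one such restriction: Baker~\cite{Baker} gave a polynomial-time approximation scheme for planar graphs, and Grohe~\cite{Grohe} extended it to all proper minor-closed classes.

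Minor-free graphs are sparse. A weaker restriction, which allows dense graphs, is to exclude an \emph{induced minor}. A graph is \emph{$H$-induced-minor-free} if $H$ cannot be obtained from it by deleting vertices and contracting edges. Two separate lines of work have produced \emph{quasipolynomial-time approximation schemes} (QPTASs) for classes of this kind.

The first line concerns particular planar graphs $H$. For $H=P_t$ we get the $P_t$-free graphs, on which Bacs\'o, Lokshtanov, Marx, Pilipczuk, Tuza, and van Leeuwen~\cite{BLMPTL} solved MWIS in time $2^{\Oh(\sqrt{tn\log n})}$. This was followed by a QPTAS of Chudnovsky, Pilipczuk, Pilipczuk, and Thomass\'e~\cite{CPPT}, and by exact quasipolynomial-time algorithms when $H$ is a path~\cite{GL,PPR} or a cycle~\cite{GLPPR}. Recently Bonnet, Czy\.zewska, Masa\v{r}\'ik, Pilipczuk, and Rz\k{a}\.zewski~\cite{BCMPR} gave a QPTAS when $H$ is a disjoint union of cycles, as a step towards the case of an arbitrary planar $H$. The usual tool in this line is a balanced separator dominated by few vertices. For nonplanar $H$ such separators need not exist, because the class contains all grids.

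The second line is geometric. \emph{String graphs}, the intersection graphs of curves in the plane, exclude the 1-subdivision of $K_5$ as an induced minor. Fox and Pach~\cite{FP} gave a polynomial-time $n^{\eps}$-approximation for curves that pairwise meet a bounded number of times. Adamaszek, Har-Peled, and Wiese~\cite{AHW} gave a QPTAS for polygons, and Pilipczuk, van Leeuwen, and Wiese~\cite{PLW} gave one for connected subgraphs of a planar graph. Both schemes enumerate separating curves, so they need the representation. This is a real restriction: recognizing string graphs is NP-hard~\cite{Kratochvil}, and some string graphs have only representations of exponential size~\cite{KM}.

For general $H$, Korhonen and Lokshtanov~\cite{KL} gave an exact algorithm for \textsc{Maximum Independent Set} with running time $2^{\Oh(n^{2/3}\log n)}$. To our knowledge, the existence of a QPTAS has been open, even for all planar $H$ and even for string graphs given without a representation. Our first result settles the question for every $H$.

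\begin{theorem}\label{thm:main}
Let $H$ be a fixed graph. Given an $n$-vertex $H$-induced-minor-free graph with nonnegative vertex weights and $\eps\in(0,1)$, one can find an independent set of weight at least $1-\eps$ times the optimum in expected time $2^{\Oh(\eps^{-2}\log^4 n)}$.
\end{theorem}

The guarantee on the weight holds in every run. This algorithm and all those below can be made deterministic at the cost of a factor $\log^2 n$ in the exponent (Remark~\ref{rem:det}). Thus, unless NP has quasipolynomial-time algorithms, a class closed under induced minors admits a QPTAS for MWIS if and only if it is not the class of all graphs.

Our starting point is the method of Bacs\'o et al.~\cite{BLMPTL}: branch on a vertex of large degree while there is one, and use a small balanced separator once there is none. They obtain the separator from Gy\'arf\'as' path-growing argument, and deduce that $P_t$-free graphs with $m$ edges have treewidth $\Oh(t\sqrt m)$. Separators of size $\Oh(\sqrt m)$ are now known in every class that excludes an induced minor~\cite{KL}. If we raise the degree threshold to $n/\log^{\Oh(1)}n$, then the branching takes only quasipolynomial time, and the separator still contains only a small fraction of the vertices. However, we cannot afford to discard the separator, since it may contain the whole optimum solution.

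We resolve this by taking degrees and separator sizes with respect to an auxiliary measure on the vertices, which the algorithm changes as it runs. On finding a separator of small measure, the algorithm tries two options: it discards the separator, or it \emph{doubles the measure} of its vertices. If the separator carries little of the optimum, then the first option loses little. Otherwise the second option moves the measure closer to the optimum in relative entropy, and this cannot happen often.

Doubling is a classical device, used for instance by Clarkson~\cite{Clarkson} and by Br\"onnimann and Goodrich~\cite{BG}, and relative entropy is a standard potential for multiplicative updates~\cite{AHK}. Branching on vertices whose neighborhoods are large in an auxiliary sense appears in~\cite{CPPT,GL,PPR}. What we add is the use of reweighting to steer a separator away from an unknown solution. This removes the need for separators with a short description, such as a few dominating vertices or a simple curve.

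The method is not limited to independent sets. Recall that $\cmso$ is monadic second-order logic with quantification over vertex and edge sets and with modular counting.

\begin{theorem}\label{thm:cmso}
Let $H$ be a fixed graph, and let $\Pi$ be a fixed nonempty hereditary class of graphs that has bounded treewidth and is defined by a $\cmso$ sentence. Given an $n$-vertex $H$-induced-minor-free graph $G$ with nonnegative vertex weights and $\eps\in(0,1)$, one can find a set $F$ with $G[F]\in\Pi$, of weight at least $1-\eps$ times the maximum weight of such a set, in expected time $2^{\Oh(\eps^{-4}\log^5 n)}$.
\end{theorem}

Bonnet et al.~\cite{BCMPR} obtained a scheme for largest induced subgraphs of this kind when $H$ is a disjoint union of cycles.

Finally, Theorem~\ref{thm:main} carries over to several other problems by standard reductions. Two vertex sets \emph{touch} if they intersect or are joined by an edge. In \textsc{$d$-Scattered Set} we look for a heaviest set of vertices at pairwise distance at least $d$.

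\begin{theorem}\label{thm:apps}
For every fixed graph $H$, each of the following problems has a QPTAS.
\begin{enumerate}
\item Given weighted connected vertex sets in an $H$-induced-minor-free graph, find a heaviest subfamily in which no two sets touch.
\item Given weighted connected vertex sets in an $H$-minor-free graph, find a heaviest subfamily of pairwise disjoint sets.
\item \textsc{$d$-Scattered Set} on $H$-induced-minor-free graphs, where $d$ is even and may be part of the input.
\item \textsc{Minimum Weight Vertex Cover} on $H$-induced-minor-free graphs.
\end{enumerate}
\end{theorem}

The second item extends the packing theorem of~\cite{PLW} from planar graphs to minor-free graphs. The parity condition in the third item cannot be dropped.

Section~\ref{sec:prelim} fixes notation and gives a bound on the size of recursion trees. In Section~\ref{sec:sep} we derive the separator lemma for an arbitrary measure. Theorems~\ref{thm:main} and~\ref{thm:cmso} are proved in Section~\ref{sec:alg}, and Theorem~\ref{thm:apps} in Section~\ref{sec:apps}.

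\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple. We write $N[X]$ and $N(X)$ for the closed and open neighborhoods of a vertex set $X$, and $G[X]$ for the subgraph that it induces. A set $X$ is \emph{connected} if $G[X]$ is nonempty and connected. Components are identified with their vertex sets. A class is \emph{hereditary} if it is closed under vertex deletion. A \emph{balanced separator} of an $n$-vertex graph $G$ is a set $S$ such that every component of $G-S$ has at most $2n/3$ vertices.

An \emph{induced minor model} of $H$ in $G$ is a family $(Y_u)_{u\in V(H)}$ of disjoint connected sets such that distinct sets $Y_u,Y_v$ are joined by an edge exactly when $uv\in E(H)$. Such a model exists if and only if $H$ is an induced minor of $G$. We denote by $\dot H$ the graph obtained from $H$ by subdividing every edge once, and identify $V(\dot H)$ with $V(H)\cup E(H)$.

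Two kinds of vertex weights will be used. The \emph{weight} $w$ is the nonnegative objective function given in the input. A \emph{measure} $\mu$ is a function with positive integer values that is maintained by the algorithm. Both are extended to sets by summation. The measure $\mathbf 1$ has value $1$ everywhere, and $\mu^X$ is obtained from $\mu$ by doubling the values on $X$. We use the same symbol for a measure and its restrictions.

Logarithms are to base $2$. We use the estimates $\log(1+x)\le 2x$ and $\log(1-x)\le -x$ for $0\le x<1$. A QPTAS is an algorithm that, for each fixed $\eps>0$, finds a solution within a factor $1\pm\eps$ of the optimum in time $2^{\log^{\Oh(1)}n}$. We assume that $n\ge2$ and that $1/\eps$ is an integer, and we suppress factors polynomial in the bit length of $w$. Hidden constants may depend on $H$ and $\Pi$.

\subsection{Size of recursion trees}

In our first algorithm, the branch that only deletes one vertex has to be counted separately from the others.

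\begin{lemma}\label{lem:tree}
Let $T$ be a rooted tree in which every node has at most $n+1$ children. Suppose that at every node at most one edge to a child is called \emph{free}, and that every path starting at the root has at most $n$ free edges and at most $q$ other edges. Then $T$ has at most $(n+1)^{2q+2}$ nodes.
\end{lemma}
\begin{proof}
A path from the root with $i$ non-free edges is determined by the $i$ children chosen along these edges and by the lengths of the $i+1$ possibly empty runs of free edges. Hence there are at most $(n+1)^{2i+1}$ such paths. Summing over $0\le i\le q$ gives the bound.
\end{proof}

\section{Separators of small measure}\label{sec:sep}

The structural fact behind our algorithms is the following theorem. It generalizes the separator theorems of Matou\v{s}ek~\cite{Matousek} and Lee~\cite{Lee} for string graphs and region intersection graphs.

\begin{theorem}[Korhonen and Lokshtanov~\cite{KL}]\label{thm:KL}
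For every graph $H$ there is a positive integer $K_H$ such that every $H$-induced-minor-free graph with $m$ edges has a balanced separator of size at most $K_H\sqrt{m+1}$. Such a separator can be found in randomized polynomial time.
\end{theorem}

The size and balance of a separator can be checked. By repeating the algorithm until it succeeds, we may assume that it is always correct and runs in expected polynomial time.

To pass from cardinality to an arbitrary measure we will replace vertices by cliques. We treat a more general operation, which is needed again in Section~\ref{sec:apps}. Let $(X_i)$ be a finite family of connected sets in $G$, with repetitions allowed. Its \emph{touching graph} has one vertex for each index $i$, and distinct indices $i,j$ are adjacent when $X_i$ and $X_j$ touch. The next lemma is a variant of arguments in~\cite{KL,Lee}; touching graphs are used under the name \emph{blob graphs} in~\cite{GLPPR}.

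\begin{lemma}\label{lem:touch}
If $G$ is $H$-induced-minor-free, then the touching graph of any family of connected sets in $G$ is $\dot H$-induced-minor-free.
\end{lemma}
\begin{proof}
Suppose that $(M_a)_{a\in V(\dot H)}$ is an induced minor model of $\dot H$ in the touching graph, and put $Y_a=\bigcup_{i\in M_a}X_i$. Each $Y_a$ is connected in $G$, and for $a\ne b$ the sets $Y_a,Y_b$ touch if and only if $ab\in E(\dot H)$.

For each edge $e=uv$ of $H$, take a shortest path from $Y_u$ to $Y_v$ in the connected graph $G[Y_u\cup Y_e\cup Y_v]$, and let $P_e$ be the set of its internal vertices. Since $Y_u$ and $Y_v$ do not touch, $P_e$ is a nonempty connected subset of $Y_e\setminus(Y_u\cup Y_v)$. No two of the sets $Y_u$ with $u\in V(H)$ touch, and no two of the sets $P_e$ touch. Moreover, $P_e$ is disjoint from every $Y_u$ with $u\in V(H)$, and is joined to it by an edge exactly when $u$ is an end of $e$. Adding each $P_e$ to the set $Y_u$ of one of its ends therefore gives an induced minor model of $H$ in $G$, a contradiction.
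\end{proof}

The main result of this section says that after the vertices of large degree are set aside, there is a separator of small measure.

\begin{lemma}\label{lem:sep}
For every graph $H$ there is a rational constant $c\in(0,1]$ with the following property. Let $G$ be an $n$-vertex $H$-induced-minor-free graph, let $\mu$ be a measure on a nonempty set $U\subseteq V(G)$, let $0<\eta\le 1/20$, and put
\[
\delta=c\eta^2,\qquad Z=\{v\in U:\ \mu(N[v]\cap U)>\delta\mu(U)\}.
\]
Then there is a set $S\subseteq U\setminus Z$ such that $\mu(S)\le\eta\mu(U)$ and every component $C$ of $G[U\setminus(Z\cup S)]$ satisfies $\mu(C)\le\frac34\mu(U)$. It can be found in expected time polynomial in $1/\eta$ and the size of the input.
\end{lemma}
\begin{proof}
Let $K=K_{\dot H}$ and $c=1/(3K^2)$. Put $M=\lceil n/\delta\rceil$, and for $v\in U\setminus Z$ let $m_v=\lceil M\mu(v)/\mu(U)\rceil\ge1$. Let $G^*$ be the touching graph of the family that consists of $m_v$ copies of $\{v\}$ for each $v\in U\setminus Z$. By Lemma~\ref{lem:touch}, $G^*$ is $\dot H$-induced-minor-free.

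The graph $G^*$ has at most $M+n\le(1+\delta)M\le 2M$ vertices. By the definition of $Z$, its degrees are at most $\delta M+n\le2\delta M$. Hence it has at most $2\delta M^2$ edges. As $\delta M^2\ge1$, Theorem~\ref{thm:KL} gives a balanced separator $S^*$ of $G^*$ with
\[
|S^*|\le K\sqrt{3\delta M^2}=\eta M .
\]
Let $S$ consist of the vertices of $U\setminus Z$ all of whose copies lie in $S^*$. Then $M\mu(S)/\mu(U)\le\sum_{v\in S}m_v\le\eta M$.

Let $C$ be a component of $G[U\setminus(Z\cup S)]$. Every vertex of $C$ has a copy outside $S^*$, so the copies of vertices of $C$ that lie outside $S^*$ form a connected set in $G^*-S^*$. Consequently
\[
M\,\frac{\mu(C)}{\mu(U)}\le\sum_{v\in C}m_v\le\frac23(1+\delta)M+\eta M\le\frac34M,
\]
where we used $\eta\le1/20$ and $\delta\le1/400$. The time bound holds because $G^*$ has $\Oh(n/\eta^2)$ vertices.
\end{proof}

\section{Approximation schemes based on reweighting}\label{sec:alg}

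Throughout this section $G$ is the $n$-vertex input graph, $L=\lceil\log n\rceil$, and $c$ is the constant of Lemma~\ref{lem:sep}. Both algorithms maintain a set $U$ of undecided vertices, a measure $\mu$ on $U$, and a counter $s\ge0$ that limits the depth of the recursion. For a solution $F\subseteq U$, which the algorithm does not know, we define the \emph{potential}
\[
\Psi(F,U,\mu,s)=\sum_{v\in F}w(v)\left(s+\log\frac{\mu(U)}{\mu(v)}\right).
\]
The term of $v$ is at least $s\,w(v)$, and it does not increase when other vertices are removed from $U$. We will show that the weight lost by the algorithms is at most a small multiple of $\Psi$. The following lemma treats the two things that can be done with a separator.

\begin{lemma}\label{lem:pot}
Let $F\subseteq U$, $s\ge 0$, and $0\le\sigma\le\eta\le1/20$.
\begin{enumerate}[(a)]
\item If $S\subseteq U$ satisfies $\mu(S)\le\eta\mu(U)$ and $w(F\cap S)\ge3\eta\,w(F)$, then
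\[\Psi(F,U,\mu^S,s+\sigma)\le\Psi(F,U,\mu,s).\]
\item If $X\subseteq U$ satisfies $w(F\cap X)\le4\eta\,w(F)$ and every component $C$ of $G[U\setminus X]$ has $\mu(C)\le\frac34\mu(U)$, then, summing over these components,
\[
\sum_C\Bigl(w(F\cap C)-20\eta\,\Psi(F\cap C,C,\mu,s+\sigma)\Bigr)\ \ge\ w(F)-20\eta\,\Psi(F,U,\mu,s).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), doubling on $S$ increases $\log\mu(U)$ by at most $\log(1+\eta)\le2\eta$, and it increases $\log\mu(v)$ by $1$ for each $v\in S$. Hence the new potential minus the old one is at most $(\sigma+2\eta)w(F)-w(F\cap S)\le0$.

For (b), the term of each $v\in F\setminus X$ decreases by at least $(\log\frac43-\sigma)w(v)\ge w(v)/4$, and the nonnegative terms of $F\cap X$ disappear. Since $w(F\setminus X)\ge(1-4\eta)w(F)\ge\frac45w(F)$, we obtain
\[
\sum_C\Psi(F\cap C,C,\mu,s+\sigma)\le\Psi(F,U,\mu,s)-\frac{w(F)}5 .
\]
After multiplication by $20\eta$, the saving is $4\eta\,w(F)$. This is at least $w(F\cap X)=w(F)-\sum_Cw(F\cap C)$.
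\end{proof}

\subsection{\textsc{Independent Set} on graphs without a fixed induced minor}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We define a recursive procedure $\Solve(U,\mu,s,\xi)$ that returns an independent subset of $U$. Here $\xi$ is the current accuracy, and the algorithm outputs $\Solve(V(G),\mathbf 1,0,\eps)$. A call sets
\[
\eta=\frac{\xi}{20L},\qquad\delta=c\eta^2
\]
and performs the first applicable step below.
\begin{enumerate}
\item If $U=\emptyset$ or $\xi\ge1$, return $\emptyset$.
\item If $s\ge2L$, return $\Solve(U,\mathbf 1,0,2\xi)$.
\item If some $v\in U$ has $\mu(N[v]\cap U)>\delta\mu(U)$, choose one such vertex and return the heavier of
\[
\Solve(U\setminus\{v\},\mu,s,\xi)\qquad\text{and}\qquad\{v\}\cup\Solve(U\setminus N[v],\mu,s+\delta,\xi).
\]
\item Otherwise compute the set $S$ of Lemma~\ref{lem:sep}, in which now $Z=\emptyset$. Return the heavier of
\[
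\Solve(U,\mu^S,s+\delta,\xi)\qquad\text{and}\qquad\bigcup_C\Solve(C,\mu,s+\delta,\xi),
\]
where $C$ ranges over the components of $G[U\setminus S]$.
\end{enumerate}
Every returned set is independent, since different components in Step~4 are not joined by edges.

We first bound the running time, which also shows that the recursion terminates. A call has at most $n+1$ children. Declare the edge to the first child in Step~3 to be free. A free edge removes a vertex from $U$, and $U$ never grows, so a path from the root has at most $n$ free edges.

Along such a path the accuracy takes the values $2^j\eps$ for $j=0,1,\ldots$, and the corresponding values of $\delta$ are $\delta_j=4^j\delta_0$, where $\delta_0=c\eps^2/(400L^2)$. Fix $j$ with $2^j\eps<1$. At this accuracy, each non-free edge from Step~3 or~4 starts with $s<2L$ and increases $s$ by $\delta_j$. There is also at most one edge from Step~2. So at most $2L/\delta_j+2\le4L/\delta_j$ non-free edges of the path leave calls of this accuracy. Summing over $j$, the path has at most
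\[
q=\lceil 6L/\delta_0\rceil=\Oh(\eps^{-2}\log^3n)
\]
non-free edges. By Lemma~\ref{lem:tree} there are $2^{\Oh(\eps^{-2}\log^4n)}$ calls, whatever separators are found. All values of $\mu$ are at most $2^q$, so the work done within one call takes expected time polynomial in $n$ and $1/\eps$. This gives the stated running time.

It remains to bound the loss.

\begin{claim}\label{cl:mis}
For every call $\Solve(U,\mu,s,\xi)$ with $\xi<1$ and every independent set $I\subseteq U$, the returned set has weight at least
\[
w(I)-\frac{\xi}{L}\,\Psi(I,U,\mu,s).
\]
\end{claim}
\begin{proof}
We use induction from the leaves of the recursion tree. Write $\Psi=\Psi(I,U,\mu,s)$, and note that $\xi/L=20\eta$ and $\delta\le\eta\le1/20$. If Step~1 applies, then $I=\emptyset$ and there is nothing to prove.

Suppose that Step~2 applies. Then $\Psi\ge2L\,w(I)$, so it suffices to show that the returned set has weight at least $(1-2\xi)w(I)$. This is trivial if $2\xi\ge1$. Otherwise it follows from the induction hypothesis, because $\Psi(I,U,\mathbf 1,0)=w(I)\log|U|\le L\,w(I)$.

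Suppose that Step~3 applies. If $v\notin I$, then $\Psi(I,U\setminus\{v\},\mu,s)\le\Psi$, and the first option is heavy enough. If $v\in I$, then $I\setminus\{v\}\subseteq U\setminus N[v]$ and $\mu(U\setminus N[v])\le(1-\delta)\mu(U)$. In the term of each vertex of $I\setminus\{v\}$ the logarithm decreases by at least $\delta$, while the counter increases by $\delta$. Hence $\Psi(I\setminus\{v\},U\setminus N[v],\mu,s+\delta)\le\Psi$, and the second option has weight at least $w(v)+w(I\setminus\{v\})-20\eta\Psi$.

Suppose that Step~4 applies. If $w(I\cap S)\ge3\eta\,w(I)$, then the first option is heavy enough by Lemma~\ref{lem:pot}(a) with $\sigma=\delta$ and the induction hypothesis. Otherwise we apply the induction hypothesis to $I\cap C$ for every component $C$. Lemma~\ref{lem:pot}(b) with $X=S$ and $\sigma=\delta$ then shows that the second option is heavy enough.
\end{proof}

Let $I$ be a maximum-weight independent set of $G$. At the root the potential is $w(I)\log n\le L\,w(I)$. By Claim~\ref{cl:mis}, the output has weight at least $(1-\eps)w(I)$.
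\end{proof}

\subsection{Induced subgraphs of bounded treewidth}

We turn to Theorem~\ref{thm:cmso}. Let $r$ bound the treewidth of the graphs in $\Pi$, and call a set $F\subseteq V(G)$ \emph{feasible} if $G[F]\in\Pi$. Subsets of feasible sets are feasible. Feasibility can be tested in polynomial time by the theorems of Bodlaender~\cite{Bodlaender} and Courcelle~\cite{Courcelle}.

Two things change. First, the neighbors of a solution vertex can no longer be deleted, so we will lower their share of the measure instead. Second, the vertices already placed in the solution link the components of $G[U]$ to each other. We deal with the second point first.

A \emph{boundaried graph} is a graph with an ordered list of distinct vertices, its boundary. Two such graphs with boundaries of equal size are \emph{glued} by taking their disjoint union and identifying corresponding boundary vertices. We use the following standard form of Courcelle's theorem~\cite{Courcelle}. For every fixed $p$, one can assign to each boundaried graph with at most $p$ boundary vertices a \emph{type} from a fixed finite set, so that replacing one side of a gluing by a graph of the same type does not affect membership in $\Pi$. On graphs of bounded treewidth the type is computable in polynomial time.

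Our boundaries will have polylogarithmic size. We split them into parts of constant size by the usual protrusion decomposition (cf.~\cite{Meta}).

\begin{lemma}\label{lem:sig}
Let $A\subseteq V(G)$. To every $R\subseteq V(G)\setminus A$ for which $A\cup R$ is feasible one can assign, in polynomial time, one of $n^{\Oh(|A|+1)}$ \emph{signatures}, so that the following holds. If $R_1$ and $R_2$ have the same signature and $Y\subseteq V(G)\setminus(A\cup N[R_1\cup R_2])$, then $A\cup R_1\cup Y$ is feasible if and only if $A\cup R_2\cup Y$ is feasible.
\end{lemma}
\begin{proof}
Compute a rooted tree decomposition of $J=G[A\cup R]$ of width at most $r$. For each vertex of $A$ mark a node whose bag contains it, and close the set of marked nodes under lowest common ancestors. At most $2|A|$ nodes are marked. Let $B$ be the union of their bags, so that $A\subseteq B$ and $|B|\le2(r+1)|A|$.

Let $D$ be a component of $J-B$. The nodes whose bags meet $D$ lie in one component of the forest of unmarked nodes. By closure under lowest common ancestors, at most one marked node has its parent in that component. Hence $N_J(D)$ is empty, or lies in one marked bag, or lies in the union of the bags of a marked node and its nearest marked proper ancestor. It follows that $|N_J(D)|\le2r+2$, and that only $\Oh(|A|+1)$ different sets occur as $N_J(D)$.

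Number the vertices of $B$, starting with those of $A$ in a fixed order. For each set $X$ that occurs as $N_J(D)$, let $J_X$ be the subgraph of $J$ induced by $X$ and all components $D$ with $N_J(D)=X$, with the edges inside $X$ removed. Its boundary is $X$, ordered by the numbering. The signature of $R$ records, in terms of the numbering, the graph $J[B]$, the sets $X$ that occur, and the types of the graphs $J_X$. Since $J[B]$ has at most $r|B|$ edges, there are $n^{\Oh(|A|+1)}$ possible signatures.

Now let $R_1,R_2,Y$ be as in the statement, and let $B_1,B_2$ be the corresponding sets $B$. As $Y$ has no neighbors in $B_i\setminus A$, the numberings give an isomorphism between $G[B_1\cup Y]$ and $G[B_2\cup Y]$ that fixes $A\cup Y$. The graph $G[A\cup R_i\cup Y]$ is obtained from $G[B_i\cup Y]$ by gluing on the graphs $J_X$ of $R_i$. Corresponding graphs $J_X$ have equal types. Replacing them one at a time turns $G[A\cup R_1\cup Y]$ into a copy of $G[A\cup R_2\cup Y]$ without affecting membership in $\Pi$.
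\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cmso}]
Put
\[
\lambda=\frac{\eps}{L+1},\qquad\eta=\frac{\lambda}{20},\qquad\delta=c\eta^2,\qquad\gamma=\frac{\eta\delta}{4(2r+1)}.
\]
The algorithm first builds a recursion tree, and then runs a dynamic program on it. A node is labeled $(U,A,\mu,s)$, where $A$ is a set of chosen vertices disjoint from $U$. The root is $(V(G),\emptyset,\mathbf 1,1)$. With each node we associate a family of subsets of $U$, its \emph{candidates}. These families are used only in the analysis.

A node is a leaf if $U=\emptyset$ or $s\ge1/\lambda$, and then its only candidate is $\emptyset$. At any other node we compute the sets $Z$ and $S$ of Lemma~\ref{lem:sep} and create the following children.
\begin{enumerate}[(i)]
\item For each $v\in U$, the child $(U\setminus\{v\},A\cup\{v\},\mu,s+\gamma)$.
\item For each $v\in Z$, the child $(U,A,\mu^{U\setminus N[v]},s+\gamma)$.
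\item The child $(U,A,\mu^S,s+\gamma)$.
\item For each component $C$ of $G[U\setminus(Z\cup S)]$, the child $(C,A,\mu,s+\gamma)$.
\end{enumerate}
The candidates of the node are:
\begin{itemize}
\item the sets $\{v\}\cup R$, where $R$ is a candidate of the child for $v$ in (i);
\item the candidates of the children in (ii) and (iii);
\item the unions formed by taking one candidate from each child in (iv).
\end{itemize}
By the last rule and induction, $\emptyset$ is a candidate of every node. The tree has depth at most $q=\lceil1/(\lambda\gamma)\rceil=\Oh(\eps^{-4}\log^4n)$, and a node has at most $3n+1$ children. So it can be built in expected time $n^{\Oh(q)}$, and $|A|\le q$ at every node.

\begin{claim}\label{cl:cand}
For every node $(U,A,\mu,s)$ and every feasible $F\subseteq U$, the node has a candidate $R\subseteq F$ with $w(R)\ge w(F)-\lambda\Psi(F,U,\mu,s)$.
\end{claim}
\begin{proof}
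If $w(F)=0$ or the node is a leaf, then the right-hand side is at most $0$ and we take $R=\emptyset$. Otherwise we use induction from the leaves and distinguish four cases. Recall that $\lambda=20\eta$.

First, suppose that some $v\in F$ has $w(v)\ge\gamma\,w(F)$. We pass to the child for $v$ in (i), with the set $F\setminus\{v\}$. The term of $v$ disappears, and it was at least $w(v)$ because $s\ge1$. The other terms grow by at most $\gamma\,w(F)$ in total. So the potential does not increase, and we add $v$ to the candidate given by induction.

Second, suppose that some $v\in Z$ has $w(F\cap N[v])\le\frac\delta4w(F)$. We pass to the child for $v$ in (ii). Its measure $\mu'$ satisfies
\[
\mu'(U)=2\mu(U)-\mu(N[v]\cap U)\le2\left(1-\tfrac\delta2\right)\mu(U).
\]
Hence $\log\frac{\mu'(U)}{\mu'(u)}-\log\frac{\mu(U)}{\mu(u)}$ is at most $-\delta/2$ for $u\notin N[v]$, and at most $1-\delta/2$ for $u\in N[v]$. The new potential minus the old one is at most $(\gamma-\frac\delta2)w(F)+w(F\cap N[v])\le0$, and induction applies.

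Third, suppose that $w(F\cap S)\ge3\eta\,w(F)$. We pass to the child in (iii) and use Lemma~\ref{lem:pot}(a) with $\sigma=\gamma$.

Finally, suppose that none of these cases holds. Since $G[F]$ has treewidth at most $r$, its edges can be oriented with all outdegrees at most $r$. Every vertex of $F$ has weight less than $\gamma\,w(F)$, so
\[
\sum_{v\in F}w(v)\,w(F\cap N[v])=\sum_{v\in F}w(v)^2+2\sum_{uv\in E(G[F])}w(u)w(v)\le(2r+1)\gamma\,w(F)^2 .
\]
As the second case fails, the left-hand side is at least $w(F\cap Z)\cdot\frac\delta4w(F)$. By the choice of $\gamma$ we get $w(F\cap Z)\le\eta\,w(F)$. As the third case fails, $w(F\cap(Z\cup S))\le4\eta\,w(F)$. We apply induction to $F\cap C$ at each child in (iv) and take the union of the resulting candidates. It is heavy enough by Lemma~\ref{lem:pot}(b) with $X=Z\cup S$ and $\sigma=\gamma$.
\end{proof}

Let $F$ be a feasible set of maximum weight. At the root its potential is at most $(L+1)w(F)$. By Claim~\ref{cl:cand} the root has a candidate $R\subseteq F$ with $w(R)\ge(1-\eps)w(F)$, and $R$ is feasible because $\Pi$ is hereditary. It remains to find a feasible set that is at least as heavy as every feasible candidate of the root.

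Let $U$ and $A$ be disjoint, and let $\cR$ and $\cT$ be families of subsets of $U$. We say that $\cT$ \emph{represents} $\cR$ for $(U,A)$ if the following holds: whenever $R\in\cR$, $Y\subseteq V(G)\setminus(A\cup N[U])$, and $A\cup R\cup Y$ is feasible, there is $R'\in\cT$ such that $w(R')\ge w(R)$ and $A\cup R'\cup Y$ is feasible. This relation is transitive. To \emph{prune} a family, we discard the sets $R$ for which $A\cup R$ is not feasible, and keep one heaviest set of each signature. By heredity and Lemma~\ref{lem:sig}, the pruned family represents the original one. It has $n^{\Oh(|A|+1)}$ members.

Working from the leaves up, we compute at each node $(U,A,\mu,s)$ a pruned table that represents its candidates for $(U,A)$. At a leaf we prune $\{\emptyset\}$. At any other node we take the union of the following families and prune it.

From the children in (ii) and (iii) we take their tables. From the child for $v$ in (i) we take its table, with $v$ added to each member. This represents the corresponding candidates, since every set $Y$ allowed for $(U,A)$ is also allowed for $(U\setminus\{v\},A\cup\{v\})$.

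For (iv), let $C_1,\ldots,C_p$ be the components, with tables $\cT_1,\ldots,\cT_p$. Set $\cT'_0=\{\emptyset\}$, and obtain $\cT'_i$ by pruning $\{R\cup Q:R\in\cT'_{i-1},\,Q\in\cT_i\}$. We claim that $\cT'_i$ represents, for $(C_1\cup\dots\cup C_i,A)$, the unions of candidates of the first $i$ children. Indeed, let $R\cup Q$ be such a union, with $R\subseteq C_1\cup\dots\cup C_{i-1}$ and $Q\subseteq C_i$, and let $Y$ be an allowed set with $A\cup R\cup Q\cup Y$ feasible. Different components do not touch. So, by induction on $i$, we may replace $R$ by some $R'\in\cT'_{i-1}$, using $Y\cup Q$ in the role of $Y$. We may then replace $Q$ by a member of $\cT_i$, using $Y\cup R'$ in that role. Neither replacement decreases the weight or destroys feasibility, which proves the claim. We take the family $\cT'_p$. Since $C_1\cup\dots\cup C_p\subseteq U$, it also represents these unions for $(U,A)$.

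At the root we have $A=\emptyset$, so all members of the table are feasible. Taking $Y=\emptyset$ shows that the heaviest member has weight at least $(1-\eps)w(F)$, and we output it. All tables have size $n^{\Oh(q)}$, so the total expected time is $n^{\Oh(q)}=2^{\Oh(\eps^{-4}\log^5n)}$.
\end{proof}

\begin{remark}\label{rem:det}
Randomness is used only in Theorem~\ref{thm:KL}, and it can be removed as follows. Suppose that some $k$ vertices of a $p$-vertex graph can be deleted so that every component has at most $p/2$ vertices. Then the deterministic polynomial-time algorithm of Leighton and Rao~\cite{LR} (see also~\cite{BGHK}) finds a balanced separator of size $\Oh(k\log p)$. For the graph $G^*$ in Lemma~\ref{lem:sep}, applying Theorem~\ref{thm:KL} to $G^*$ and then to the largest remaining component shows that we may take $k\le2K\sqrt{|E(G^*)|+1}$. We may assume $\eps\ge1/n$, as otherwise exhaustive search is fast enough. The proof of Lemma~\ref{lem:sep} then goes through with $c=c'/L^2$ for a small constant $c'=c'(H)>0$, since $G^*$ still has $n^{\Oh(1)}$ vertices. In both theorems the exponent of the running time is proportional to $1/c$, so it grows by a factor $\Oh(\log^2n)$.
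\end{remark}

\section{Packing and covering problems}\label{sec:apps}

Each part of Theorem~\ref{thm:apps} is a polynomial-time reduction to Theorem~\ref{thm:main}, which we use in its deterministic form.

\begin{proof}[Proof of Theorem~\ref{thm:apps}]
The first problem is MWIS on the touching graph of the given family. By Lemma~\ref{lem:touch} this graph is $\dot H$-induced-minor-free, so Theorem~\ref{thm:main} applies.

For the second problem, let $G$ be the given $H$-minor-free graph and let $h=\max(4,|V(H)|)$. Then $G$ has no $K_h$ minor. Since $h\ge4$, neither does $\dot G$, so $\dot G$ is $K_h$-induced-minor-free. Replace each given set $X$ by the connected set $X\cup E(G[X])$ of $\dot G$. Two of the new sets touch if and only if the original sets intersect. Hence we have an instance of the first problem.

For the third problem, assign to each vertex $v$ the ball of radius $d/2-1$ around it, with weight $w(v)$. Two of these balls touch if and only if their centers are at distance at most $d-1$. Again we have an instance of the first problem.

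For the fourth problem we use the theorem of Nemhauser and Trotter~\cite{NT}. It finds in polynomial time disjoint sets $V_1,V'\subseteq V(G)$ with two properties. Every vertex cover of $G[V']$ has weight at least $w(V')/2$. Moreover, adding $V_1$ to a vertex cover of $G[V']$ gives a vertex cover of $G$, which is optimal if the former is. Let $\tau$ be the minimum weight of a vertex cover of $G[V']$, and let $\alpha=w(V')-\tau$ be the maximum weight of an independent set in this graph. Then $\alpha\le\tau$. Theorem~\ref{thm:main} gives an independent set $I\subseteq V'$ with $w(I)\ge(1-\eps)\alpha$. The vertex cover $V_1\cup(V'\setminus I)$ has weight at most $w(V_1)+\tau+\eps\alpha\le(1+\eps)(w(V_1)+\tau)$.
\end{proof}

\subsection{A lower bound for \textsc{Scattered Set}}

The restriction to even $d$ in Theorem~\ref{thm:apps} is necessary already for chordal graphs, which are the $C_4$-induced-minor-free graphs. This follows from a known construction (see Eto, Guo, and Miyano~\cite{EGM}, and~\cite{BLMPTL} for $d=3$), which we recall.

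Let $d=2\ell+3$ with $\ell\ge0$, and let $G$ be a nonempty graph without isolated vertices. In $\dot G$, turn $E(G)$ into a clique and attach a pendant path with $\ell$ edges to every vertex of $V(G)$. The resulting graph is chordal. A vertex of the clique is at distance less than $d$ from every vertex, and each pendant path contains at most one vertex of a $d$-scattered set. The largest distance between the paths at $u$ and $v$ is attained by their tips. It is $d-1$ if $uv\in E(G)$ and $d$ otherwise. Hence the largest $d$-scattered set has the same size as the largest independent set of $G$. By~\cite{Zuckerman}, for fixed odd $d\ge3$ there is no quasipolynomial-time constant-factor approximation on chordal graphs, unless every problem in NP can be solved in quasipolynomial time.

\end{document}
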